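\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\D{\mathcal D}\def\J{\mathcal J}\def\C{\mathcal C}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title{The Berry-Esseen Theorem to All Orders for the Circular $\beta$-ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$ we expand the law of the number of points of the circular
$\beta$-ensemble in an arc, with an error smaller than any power of the mean
number of points. The expansion is uniform over mesoscopic and macroscopic arcs.
It gives the sharp constant in the Berry-Esseen theorem and a local limit
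theorem. We deduce it from a complete expansion of the generating function at
all complex arguments, whose main input is an exact differential equation in the
angle for the characteristic function of the Pr\"ufer phase. The results extend
to the Sine$_\beta$ process. As an application, we obtain the complete large
distance expansion of its pair correlation function.
\end{abstract}

\section{Introduction}
For $\beta>0$, the circular $\beta$-ensemble (C$\beta$E) is the law of $n$ angles
in $[0,2\pi)$ with density proportional to
$\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$. Let $N=N_n(0,\theta)$ count the
angles in $(0,\theta)$. Passing to the complementary arc, we may assume
$\theta\in(0,\pi]$. We write
\[
\widetilde N=N-\frac{n\theta}{2\pi},\qquad L=2n\sin\frac\theta2,\qquad
\tau=\frac2\beta,\qquad \sigma^2=\frac{2\ln L}{\pi^2\beta},
\]
and note that $L\le n\theta\le\pi L/2$.

Killip \cite{Ki} proved the central limit theorem for a fixed arc, and Najnudel
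and Vir\'ag \cite{NV} bounded the variance uniformly in the arc. Feng, Tian and
Wei \cite{FTW} showed that the variance is $\sigma^2+O(1)$, and that
$\widetilde N/\sigma$ is within $C(\ln L)^{-1/2}$ of the standard Gaussian in
Kolmogorov distance.

Finer information is a Fisher-Hartwig problem with two jumps. For $\beta=2$,
Basor and Tracy \cite{BT} conjectured that the leading asymptotics is a sum over
integer shifts of the jump parameters, and Deift, Its and Krasovsky \cite{DIK}
proved this; see \cite{CK} for merging singularities. For other $\beta$ there are
conjectures of Forrester and Frankel \cite{FF}, and related predictions for the
variance and cumulants \cite{SLMS}. The closest result to ours is due to Chhaibi,
M\'eliot, Najnudel and Nikeghbali \cite{CMNN}. They prove the leading
Fisher-Hartwig asymptotics for all $\beta$, with root singularities and real
exponential weights of the argument, and they treat genuine jumps in a
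neighborhood of zero. For a fixed arc, they deduce the limiting transform of $N$,
its higher cumulants and moderate deviations.

Here we treat jumps of every size, to every order, uniformly in the arc. This
determines the law of $N$ to any polynomial accuracy. Put $b_k=\beta k/2$ and
define the even entire functions
\begin{equation}\label{c}
c(\mu)=\lim_{n\to\infty}n^{4\mu^2/\beta}\prod_{k=1}^{n-1}
\left(\frac{\Gamma(1+b_k)^2}{\Gamma(1+b_k+\mu)\Gamma(1+b_k-\mu)}\right)^2,
\qquad \Psi(\mu)=\frac{\sin^2\pi\mu}{\pi^2\mu^2}\,c(\mu).
\end{equation}
The limit exists locally uniformly, since the $k$th factor is
$1-2\mu^2/b_k+O(k^{-2})$. The corrections are expressed in the variables
\[
p=e^{-i\theta/2}/L,\qquad q=e^{i\theta/2}/L
\]
by polynomials $P_j(\mu,p,q)$ that depend only on $\beta$. They are computed
recursively, see \eqref{P}. Each $P_j$ is homogeneous of degree $j$ in $(p,q)$,
hence of order $L^{-j}$, and
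\begin{equation}\label{Pprop}
P_0=1,\qquad P_1(\mu,p,p)=-16i\mu^3p/\beta^2,\qquad P_j(0,p,q)=0\quad(j\ge1).
\end{equation}
For an integer $K\ge1$, let $\Psi_K(\mu)=\Psi(\mu)\sum_{j<K}P_j(\mu,p,q)$, and let
$M$ be the least positive element of $\frac12+\Z$ with $4M^2\ge K\beta$. Our first
main result is the following.

\begin{thm}\label{BE}
Let $\beta>0$, $K\ge1$ and
\[
F_K(z)=\frac12-\frac12\int_{-M}^M
\frac{\Im[\Psi_K(t)e^{-2\pi itz}]}{\sin\pi t}\,L^{-4t^2/\beta}\,dt.
\]
There is $C=C(\beta,K)$ such that, for all $n$ and $\theta\in(0,\pi]$ with $L\ge2$,
\[
\sup_{k\in\Z}\left|\P[N\le k]-F_K\Big(k+\frac12-\frac{n\theta}{2\pi}\Big)\right|
\le\frac{C}{L^K}.
\]
\end{thm}

Already for $K=1$, the explicit function
\[
F_1(z)=\frac12+\int_0^M\Psi(t)L^{-4t^2/\beta}\,\frac{\sin2\pi tz}{\sin\pi t}\,dt
\]
has error $O(1/L)$, where the Gaussian approximation has error
$O((\ln L)^{-1/2})$. It also shows that the rate in \cite{FTW} is optimal for the
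Gaussian, and it identifies the constant. Let $\mathcal G$ be the standard
Gaussian distribution function.

\begin{cor}\label{sharp}
Uniformly for $L\ge2$,
\[
\sup_{x\in\R}|\P[\widetilde N/\sigma\le x]-\mathcal G(x)|
=\frac14\sqrt{\frac{\pi\beta}{\ln L}}+O\Big(\frac1{\ln L}\Big).
\]
\end{cor}

Theorem \ref{BE} comes from our second main result. Since $\E e^{2\pi i\lambda N}$
has period one, the strip in its statement accounts for all complex $\lambda$.

\begin{thm}\label{FH}
Let $K\ge1$ and $R>0$. Uniformly for $L\ge2$, $|\Re\lambda|\le1/2$ and
$|\Im\lambda|\le R$,
\[
\E e^{2\pi i\lambda\widetilde N}
=\sum_{m\in\Z,\ |m|<M}e^{imn\theta}\,\Psi_K(\lambda+m)\,L^{-4(\lambda+m)^2/\beta}
+O\big(L^{4(\Im\lambda)^2/\beta-K}\big).
\]
\end{thm}

For fixed $\theta$ and $\lambda$ near the imaginary axis, the leading term is the
limiting transform of \cite{CMNN}. For $\beta=2$ we have
$\Psi(\mu)=G(1+\mu)^2G(1-\mu)^2$, with $G$ the Barnes function, and the leading
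terms are those of Basor and Tracy.

\begin{cor}\label{local}
Let $L\ge2$, $k\in\Z$, $y=k-n\theta/(2\pi)$ and $s=-y/(2\pi\sigma^2)$. Uniformly
for $|y|\le R\ln L$,
\begin{align}
\P[N=k]&=e^{-y^2/(2\sigma^2)}\Big(\int_{-M}^M\Psi_K(t+is)e^{-2\pi^2\sigma^2t^2}dt
+O(L^{-K})\Big)\label{llt}\\
&=\frac{e^{-y^2/(2\sigma^2)}}{\sqrt{2\pi}\,\sigma}\,\Psi(is)
\Big(1+O\Big(\frac1{\ln L}\Big)\Big).\label{llt2}
\end{align}
Moreover,
\begin{equation}\label{var}
\operatorname{Var}N=\sigma^2-\frac{\Psi_K''(0)}{4\pi^2}
-\sum_{0<|m|<M}\frac{c(m)e^{imn\theta}}{2\pi^2m^2L^{4m^2/\beta}}
\sum_{j<K}P_j(m,p,q)+O(L^{-K}).
\end{equation}
\end{cor}

To describe the proof, we recall the Pr\"ufer phases. Let $\E_b$ denote
integration against the density $\frac b\pi(1-|\gamma|^2)^{b-1}$ on the unit
disk. Let $\gamma_k$, $k\ge0$, be independent, with this density for $b=b_{k+1}$.
Set
\[
T_\gamma(\phi)=\phi+2\Im\ln\frac{1-\gamma}{1-\gamma e^{i\phi}},\qquad
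\psi_0=\theta,\qquad \psi_{k+1}=\theta+T_{\gamma_k}(\psi_k).
\]
By \cite{Ki,KS}, if $\eta$ is independent and uniform on $[0,2\pi)$, then
\begin{equation}\label{rep}
N\ \text{has the law of}\ \lfloor(\psi_{n-1}-\eta)/(2\pi)\rfloor+1.
\end{equation}
The key lemma concerns the entire function
$a_\nu=\E e^{i\nu(\psi_{n-1}-n\theta)}$, which was estimated for small real $\nu$
in \cite{FTW}.

\begin{lem}\label{key}
There are polynomials $U_{m,j}(\mu,p,q)$, $|m|\le j$, homogeneous of degree $j$ in
$(p,q)$, such that $U_{0,0}=1$ and $(\mu+m)^2$ divides $U_{m,j}$ when $m\ne0$. For
all $K,R>0$ the following hold for $L\ge1$ and $|\Im\nu|\le R$.
\begin{enumerate}
\item[(i)] If $J\ge K+4R^2/\beta$, then uniformly for bounded $\nu$,
\[
a_\nu=\sum_{|m|\le j<J}e^{-imn\theta}c(\nu-m)L^{-4(\nu-m)^2/\beta}
U_{m,j}(\nu-m,p,q)+O(L^{-K}).
\]
\item[(ii)] There are $C$ and $M_1$ such that $|a_\nu|\le C|\nu|^{1/2}L^{-K}$
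whenever $|\Re\nu|\ge M_1$.
\end{enumerate}
\end{lem}

Part (i) rests on an exact equation in $\theta$ at fixed $n$ (Lemma \ref{ode}),
which we have not found in the literature. For Sine$_\beta$, a system of this
type follows from It\^o's formula; it was used by Qu and Valk\'o \cite{QV} and by
Assiotis \cite{As}. We identify $c(\mu)$ by the same route as \cite{CMNN}, namely
the multiplicative chaos identity of \cite{CN,LN} followed by analytic
continuation. Part (ii) uses a product formula for the transition operator which
goes back to Berezin \cite{Be}, and an energy estimate in the spirit of enhanced
dissipation \cite{CKRZ}.

Since the estimates are uniform, they pass to the scaling limit of C$\beta$E, the
Sine$_\beta$ process of intensity $1/(2\pi)$.

\begin{cor}\label{sine}
Let $x>2$. Theorems \ref{BE} and \ref{FH} and Corollaries \ref{sharp} and
\ref{local} hold for the number of points of $\operatorname{Sine}_\beta$ in
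$[0,x]$, with $n\theta$ and $L$ replaced by $x$ and with $p=q=1/x$.
\end{cor}

Finally, we apply \eqref{var} to the pair correlation function
$\rho(x)=\rho^{(2)}(0,x)$ of Sine$_\beta$.

\begin{thm}\label{pair}
For every $\beta>0$ there are constants $r_{m,j}$ such that, for every $K\ge1$, as
$x\to\infty$,
\[
4\pi^2\rho(x)=1-\frac4{\beta x^2}+\sum_{4\le j<K}\frac{r_{0,j}}{x^j}
+\sum_{0<|m|<M}\frac{c(m)e^{imx}}{x^{4m^2/\beta}}
\Big(1+\sum_{1\le j<K}\frac{r_{m,j}}{x^j}\Big)+O(x^{-K}).
\]
The amplitudes are
\[
c(m)=\prod_{l=1}^{|m|}\frac{\Gamma(1+2l/\beta)^2}{\Gamma(1-2(l-1)/\beta)^2}.
\]
\end{thm}

This form was predicted by Haldane \cite{Ha} and proved for even $\beta$ by
Forrester \cite[Chapter 13]{For}. For general $\beta$, decay bounds were obtained
in \cite{QV,DM}. Assiotis \cite{As} found the leading term and lists the complete
expansion as open. The authors of \cite{CMNN} announce large distance expansions
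of Sine$_\beta$ correlations in an unpublished manuscript. We have not seen it,
and it may overlap with Theorem \ref{pair}.

Section \ref{s2} contains facts about one step of the Pr\"ufer recursion.
Lemma \ref{key} is proved in \S\ref{s3}, and the results for C$\beta$E in
\S\ref{s4}. Sections \ref{s5} and \ref{s6} deal with Sine$_\beta$. Constants may
depend on $\beta$, on the orders of the expansions and on the compact sets
involved, but never on $n$ or $\theta$.

\section{Preliminary results}\label{s2}
Write $T=T_\gamma(\phi)$ and $u=e^{i\phi}$, and use primes for derivatives in
$\phi$. The map $T_\gamma$ is increasing, fixes each point of $2\pi\Z$, and
satisfies $|T-\phi|<2\pi$. Also $T$ is harmonic in $\gamma$, so $\E_bT=\phi$.
Define
\[
S_bF(\phi)=\E_bF(T),\qquad e_\nu(\phi)=e^{i\nu\phi},\qquad
A_\nu=A^{(n)}_\nu=\E e_\nu(\psi_{n-1})=e^{in\nu\theta}a_\nu.
\]
The recursion gives
\begin{equation}\label{step}
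A^{(n+1)}_\nu=e^{i\nu\theta}\,\E[(S_{b_n}e_\nu)(\psi_{n-1})].
\end{equation}

\begin{lem}\label{taylor}
There are polynomials $\kappa_{m,j}(\nu)$, $|m|\le j$, with $\kappa_{0,0}=1$ and
$\kappa_{0,1}=-2\nu^2$, such that for every $J\ge1$, uniformly for bounded $\nu$,
$b\ge\beta/2$ and $\phi\in\R$,
\[
S_be_\nu=\sum_{|m|\le j<J}\kappa_{m,j}(\nu)b^{-j}e_{\nu+m}+O(b^{-J}|e_\nu|).
\]
\end{lem}
\begin{proof}
Expand $((1-z)/(1-zu))^\nu=\sum_lg_l(\nu,u)z^l$. Each $g_l$ is a polynomial, of
degree at most $l$ in $u$, and $g_1=\nu(u-1)$. The function
\[
e^{i\nu(T-\phi)}=\sum_{l,l'}g_l(\nu,u)g_{l'}(-\nu,\bar u)\gamma^l\bar\gamma^{l'}
\]
is bounded on the disk. Hence its Taylor polynomial of degree $2J-1$ has
remainder $O(|\gamma|^{2J})$ on the whole disk. Now use
$\E_b\gamma^l\bar\gamma^{l'}=\delta_{ll'}\,l!/((b+1)\cdots(b+l))$ and expand in
$1/b$.
\end{proof}

\begin{lem}\label{apriori}
For each $R$ there are $B,C>0$ such that $|a_\nu|\le CL^B$ whenever
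$|\Im\nu|\le R$ and $L\ge1$.
\end{lem}
\begin{proof}
It suffices to bound $\E e^{s(\psi_{n-1}-n\theta)}$ for real $|s|\le R$. Let $F$
interpolate $e^{s\phi}$ linearly between the points of $2\pi\Z$. Then $F$ is
comparable to $e^{s\phi}$ and $F(\phi+\theta)\le e^{C\theta}F(\phi)$. Moreover
$S_bF=F$, because $T$ has mean $\phi$ and stays in the interval of linearity
containing $\phi$. So $\E e^{s(\psi_{k-1}-k\theta)}\le C$ for
$k=\lceil1/\theta\rceil\le n$. By Lemma \ref{taylor} with $J=1$, each later step
multiplies this expectation by at most $1+C/k$. The product of these factors is
at most $C(n\theta)^B$.
\end{proof}

Let $\C F=|e^{i\phi}-1|^2F''$, so that
$\C e_\nu=\nu^2(e_{\nu+1}-2e_\nu+e_{\nu-1})$.

\begin{lem}\label{ident}
If $b\ge10$ and $F\in C^2(\R)$, then $S_bF\in C^2(\R)$ and
\begin{align}
\C S_bF&=S_b\C F,\label{i1}\\
b(S_bF)'-\sin\phi\,(S_bF)''&=S_b(bF'+\sin\phi\,F''),\label{i2}\\
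S_{b+1}F&=S_bF-\frac{S_b\C F}{b(b+1)}.\label{i3}
\end{align}
\end{lem}
\begin{proof}
We may take $F$ real. Direct computation gives
\begin{gather*}
T'=\frac{1-|\gamma|^2}{|1-\gamma u|^2}=1+2\Re\frac{\gamma u}{1-\gamma u},\qquad
i\partial_{\bar\gamma}T=\frac{1-\bar u}{(1-\bar\gamma)(1-\bar\gamma\bar u)},\\
e^{iT}-1=\frac{(u-1)(1-|\gamma|^2)}{(1-\gamma u)(1-\bar\gamma)}.
\end{gather*}
The derivatives of $F(T)$ used below are $O((1-|\gamma|)^{-4})$. Since $b\ge10$,
we may differentiate under $\E_b$ and integrate by parts without boundary terms.

Let $T_0'$ be the value of $T'$ at $\phi=0$, and let $\omega=\arg\gamma$. Then
$\partial_\omega T=T'-T_0'$ and $\partial_\omega T'=T''$. Thus
$\E_b\partial_\omega[F'(T)T']=0$ becomes
\begin{equation}\label{second}
(S_bF)''=\E_b[F''(T)T'T_0'].
\end{equation}
As $|e^{iT}-1|^2=|u-1|^2T'T_0'$, this proves \eqref{i1}.

Next, apply $b\,\E_b[\gamma h]=\E_b[(1-|\gamma|^2)\partial_{\bar\gamma}h]$ to
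$h=uF'(T)/(1-\gamma u)$ and take twice the real part. We get
\begin{equation}\label{ibp}
b\,\E_b[(T'-1)F'(T)]=\E_b\Big[F''(T)\,T'\,\Im\frac{2(u-1)}{1-\bar\gamma}\Big].
\end{equation}
With $\zeta=(1+\bar\gamma)/(1-\bar\gamma)$, whose real part is $T_0'$, we have
\[
T'\,\frac{2(u-1)}{1-\bar\gamma}-(e^{iT}-1)=T'(\cos\phi-1+i\zeta\sin\phi).
\]
So the right side of \eqref{ibp} equals
$\E_b[F''(T)(\sin T+T'T_0'\sin\phi)]$. Together with \eqref{second}, this is
\eqref{i2}.

Finally, put $w=1-|\gamma|^2$. Since $T$ is harmonic and
$w|\partial_{\bar\gamma}T|=|e^{iT}-1|$, we have
$(\C F)(T)=w^2\partial_\gamma\partial_{\bar\gamma}F(T)$. Two integrations by parts
and the identity
$\partial_\gamma\partial_{\bar\gamma}w^{b+1}=(b+1)(bw^{b-1}-(b+1)w^b)$ give
\eqref{i3}.
\end{proof}

We also need the following facts from \cite{LN}. Take independent Verblunsky
coefficients $\alpha_k$ with the laws of the $\gamma_k$, and let
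$\mathcal F_k=\sigma(\alpha_0,\dots,\alpha_{k-1})$. Let $\varphi_k$ be the
logarithm of the $k$th reversed monic orthogonal polynomial, with
$\varphi_k(0)=0$. The law of $\varphi_k$ is invariant under rotations of the
variable. By the Szeg\H o recursion, the $\gamma_k$ can be realized so that
\begin{equation}\label{opuc}
\psi_k=(k+1)\theta-2\Im(\varphi_k(e^{i\theta})-\varphi_k(1)),\qquad
\varphi_k(1)=\sum_{j<k}\ln(1-\gamma_j).
\end{equation}

\begin{lem}[{\cite[Propositions 2--4]{LN}}]\label{gmc}
In the open disk, $\varphi_k$ converges almost surely to a centered Gaussian
analytic function $\varphi$, and $\Im\varphi$ has covariance
$-\beta^{-1}\ln|1-z\bar w|$. For real $g$ with $g^2<2\beta$, the measures
$e^{g\Im\varphi(re^{it})}dt/\E e^{g\Im\varphi(r)}$ converge weakly in probability,
as $r\to1$, to a measure $\mathsf m^g$. For every arc $I$,
\[
\E[\mathsf m^g(I)\,|\,\mathcal F_k]=\mathsf m_k^g(I):=
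\int_I\frac{e^{g\Im\varphi_k(e^{it})}}{\E e^{g\Im\varphi_k(1)}}\,dt.
\]
\end{lem}

If $g^2<\beta$, the Gaussian second moment formula shows that the masses of arcs
converge in $L^2$ as $r\to1$. By martingale convergence,
$\mathsf m^g_k(I)\to\mathsf m^g(I)$ in $L^2$ as well. Consequently
\begin{equation}\label{mixed}
\lim_{k\to\infty}\E[\mathsf m_k^{-g}(I)\,\mathsf m_k^{g}(I')]
=\int_I\int_{I'}|e^{it}-e^{it'}|^{g^2/\beta}\,dt'\,dt.
\end{equation}

\section{The characteristic function of the Pr\"ufer phases}\label{s3}
Let $\D=n^{-1}\partial_\theta$. Then
\begin{equation}\label{pq}
\D p=\D q=-pq,\qquad \D\ln L=\frac{p+q}2,\qquad \frac1n=i(p-q).
\end{equation}
We begin with the exact equation.

\begin{lem}\label{ode}
For all $\beta>0$, $n\ge1$, $\theta\in(0,\pi]$ and complex $\nu$,
\begin{equation}\label{ODE}
\D A_\nu=i\nu A_\nu+\tau\nu^2\big(pA_{\nu+1}+qA_{\nu-1}-(p+q)A_\nu\big).
\end{equation}
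\end{lem}
\begin{proof}
Suppose first that $\beta\ge20$, so that $b_n\ge10$ and $\partial_\theta\psi_k$ is
dominated by an integrable variable. Put
\[
h(\phi)=\frac{\cos(\theta/2)-\cos(\phi-\theta/2)}{\sin(\theta/2)}
=\cot(\theta/2)(1-\cos\phi)-\sin\phi.
\]
We show by induction on $n$ that, for all $F\in C^2(\R)$,
\begin{equation}\label{pde}
\partial_\theta\E F(\psi_{n-1})=\E[(nF'+\tau hF'')(\psi_{n-1})].
\end{equation}
For $n=1$ this holds because $h(\theta)=0$. Assume it for $n$, and let
$G=F(\cdot+\theta)$ and $S=S_{b_n}$. Since $\E F(\psi_n)=\E[SG(\psi_{n-1})]$,
\[
\partial_\theta\E F(\psi_n)=\E\big[\big(S(G')+n(SG)'+\tau h(SG)''\big)(\psi_{n-1})\big].
\]
We have $n=\tau b_n$ and $h(\phi+\theta)=\cot(\theta/2)(1-\cos\phi)+\sin\phi$. By
\eqref{i1} and \eqref{i2}, the function inside the expectation is therefore
$S\big((n+1)G'+\tau h(\cdot+\theta)G''\big)$. This is \eqref{pde} for $n+1$.
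Taking $F=e_\nu$ gives \eqref{ODE}.

For general $\beta$, note that $A_\nu$ is the integral of a bounded function,
independent of $\beta$, against
$\prod_{k=1}^{n-1}\frac{b_k}\pi(1-|\gamma_{k-1}|^2)^{b_k-1}$. So it is holomorphic
in $\Re\beta>0$ and jointly continuous in $(\beta,\theta)$. The integrated form of
\eqref{ODE} thus extends to $\Re\beta>0$, and it can then be differentiated.
\end{proof}

We next look for formal solutions
$A_{\mu+m}=e^{in\mu\theta}L^{-2\tau\mu^2}v_m$, $m\in\Z$. By \eqref{pq}, $\D$ acts
on polynomials in $(p,q)$ as $-pq(\partial_p+\partial_q)$, and \eqref{ODE} becomes
\begin{equation}\label{formal}
\D v_m=imv_m-\tau(p+q)\big((\mu+m)^2-\mu^2\big)v_m
+\tau(\mu+m)^2(pv_{m+1}+qv_{m-1}).
\end{equation}

\begin{lem}\label{formallem}
Equation \eqref{formal} has a formal solution $v_m=\sum_{j\ge|m|}v_{m,j}$ with
$v_{0,0}=1$, in which $v_{m,j}(\mu,p,q)$ is a polynomial, homogeneous of degree
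$j$ in $(p,q)$. For $m\ne0$ it is divisible by $(\mu+m)^2$.
\end{lem}
\begin{proof}
Start from $v_{m,0}=\delta_{m0}$. For $m\ne0$, the part of degree $j$ of
\eqref{formal} expresses $imv_{m,j}$ through terms of degree $j-1$. By induction,
$v_{m,j}$ vanishes for $|m|>j$ and is divisible by $(\mu+m)^2$. It is also
divisible by $q$ if $m>0$, and by $p$ if $m<0$. For $m=0$, the part of degree
$j+1$ is
\[
-pq(\partial_p+\partial_q)v_{0,j}=\tau\mu^2(pv_{1,j}+qv_{-1,j}),
\]
and its right side is divisible by $pq$. The operator $\partial_p+\partial_q$ maps
the forms of degree $j$ onto those of degree $j-1$, with kernel spanned by
$(p-q)^j$. Hence for $j\ge1$ there is a unique solution $v_{0,j}$ divisible by
$q$, and we choose it.
\end{proof}

The first terms are
\begin{equation}\label{first}
v_{1,1}=i\tau(\mu+1)^2q,\qquad v_{-1,1}=-i\tau(\mu-1)^2p,\qquad
v_{0,1}=-4i\tau^2\mu^3q.
\end{equation}
Let $V$ be the matrix with entries $V_{\nu\mu}=v_{\nu-\mu}(\mu,p,q)$, indexed by a
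coset of $\Z$ in the complex plane. It is a formal series in $(p,q)$ with
constant term the identity, and its part of degree $j$ is supported on
$|\nu-\mu|\le j$. Its formal inverse $W$ has the same properties, and the
coefficients of both are polynomials in $\mu$. We write $V^J$ and $W^J$ for the
sums of the terms of degree less than $J$.

Fix $R$, take $B$ from Lemma \ref{apriori}, and let $J\ge2B+12$ be an integer. Put
$\delta(\mu)=2\tau\Re(\mu^2)$ and
\[
\Omega=\{|\Im\mu|\le R,\ \delta(\mu)\le J/2\},\qquad
\Omega'=\{|\Im\mu|\le R,\ \delta(\mu)\le J/4\}.
\]
Define
\[
y_\mu=e^{-in\mu\theta}L^{2\tau\mu^2}(W^JA)_\mu,\qquad
C_n(\mu)=y_\mu|_{\theta=\pi}.
\]

\begin{lem}\label{integrate}
The entire functions $C_n$ are bounded on $\Omega$ uniformly in $n$. For $L\ge1$
and $\mu\in\Omega$ we have $y_\mu=C_n(\mu)+O(L^{B+1-J+\delta(\mu)})$. For $L\ge1$
and bounded $\nu$ with $|\Im\nu|\le R$,
\begin{equation}\label{exp0}
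a_\nu=\sum_{\mu\in\Omega\cap(\nu+\Z)}e^{in(\mu-\nu)\theta}C_n(\mu)
L^{-2\tau\mu^2}V^J_{\nu\mu}+O(L^{1-J/2}).
\end{equation}
\end{lem}
\begin{proof}
Write \eqref{ODE} as $\D A=HA$, and let $\Lambda$ be the diagonal part of $H$.
Thus $\Lambda_{\mu\mu}=\D\ln(e^{in\mu\theta}L^{-2\tau\mu^2})$. Equation
\eqref{formal} says $\D V=HV-V\Lambda$, whence $\D W=\Lambda W-WH$. It follows
that $\D W^J+W^JH-\Lambda W^J$ is a band matrix, homogeneous of degree $J$. By
Lemma \ref{apriori}, for bounded $\mu$ in the strip,
\[
|\D y_\mu|\le CL^{B-J+\delta(\mu)},\qquad\text{and}\qquad
|y_\mu|\le C\ \text{ at }L=1.
\]
Here $\D$ is the derivative in $n\theta$, a variable comparable to $L$.

If $\mu\in\Omega$, the exponent is at most $-2$. Integrating from $L=1$ shows that
$y_\mu$ is bounded, and integrating from $\theta$ to $\pi$ gives the stated
approximation. If $\mu\notin\Omega$, integrating from $L=1$ gives
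\[
|y_\mu|L^{-\delta(\mu)}\le C(L^{1-\delta(\mu)}+L^{1+B-J})\le CL^{1-J/2}.
\]
Finally, $V^JW^J$ differs from the identity by a band matrix with entries
$O(L^{-J})$. Applying $V^J$ to $W^JA$ yields \eqref{exp0}.
\end{proof}

It remains to determine $C_n$. We first use the recursion in $n$.

\begin{lem}\label{ndep}
There is a formal series $D=1+\sum_{j\ge1}d_j(\mu)n^{-j}$ with polynomial
coefficients, independent of $J$, and a continuous function $c_*$ on $\Omega'$,
holomorphic in the interior, such that uniformly on $\Omega'$,
\[
C_n(\mu)=c_*(\mu)\Big(1+\sum_{1\le j<J}d_j(\mu)n^{-j}\Big)+O(n^{2-J/4}).
\]
\end{lem}
\begin{proof}
Let $\theta\in[2,3]$, so that $L$ is comparable to $n$, and let $\mu\in\Omega'$.
Express $y_\mu$ at size $n+1$ through $A^{(n)}$ by \eqref{step} and Lemma
\ref{taylor}, and then insert \eqref{exp0}. This gives
\begin{equation}\label{couple}
C_{n+1}(\mu)=\sum_{\mu'\in\Omega\cap(\mu+\Z)}e^{in(\mu'-\mu)\theta}\,
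r_{\mu\mu'}\,C_n(\mu')+O(n^{1-J/4}),
\end{equation}
where, with a subscript or an argument indicating the size,
\[
r_{\mu\mu'}=L_{n+1}^{2\tau\mu^2}L_n^{-2\tau\mu'^2}\sum_\nu\sum_{|m|\le j<J}
W^J_{\mu\nu}(n+1)\,e^{i(\nu-\mu)\theta}\,\kappa_{m,j}(\nu)b_n^{-j}\,
V^J_{\nu+m,\mu'}(n).
\]
Every derivative of $r_{\mu\mu'}$ in $\theta$ is $O(n^{B'})$, with $B'$
independent of the order of the derivative. Integrate \eqref{couple} against a
fixed smooth probability density supported in $(2,3)$. By repeated integration by
parts, the terms with $\mu'\ne\mu$ are smaller than any power of $n$. Thus
\[
C_{n+1}(\mu)=r_n(\mu)C_n(\mu)+O(n^{1-J/4}),
\]
where $r_n(\mu)$ is the average of $r_{\mu\mu}$.

The prefactor in $r_{\mu\mu}$ is $(1+1/n)^{2\tau\mu^2}$. So $r_n(\mu)$ has an
expansion in $1/n$ with constant term $1$ and coefficients polynomial in $\mu$.
The coefficients of order less than $J$ do not depend on $J$. The coefficient of
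$1/n$ vanishes: the parts of degree one of $W$ and $V$ cancel, and
$2\tau\mu^2+\tau\kappa_{0,1}(\mu)=0$.

We can therefore solve $D(n+1)=r_nD(n)$ in formal series. Indeed, the coefficient
of $n^{-j-1}$ expresses $jd_j$ through $d_1,\dots,d_{j-1}$ and the coefficients of
$r_n$. Let $D^J$ be the truncation of $D$ in the statement. For large $n$, the
increments of $C_n/D^J(n)$ are $O(n^{1-J/4})$. Summing them proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{key}(i)}
We first show that $c_*=c$. Let $s$ be real with $|s|<\min(R,\sqrt\beta/2)$. By
\eqref{exp0} and Lemma \ref{ndep},
\begin{equation}\label{lim}
n^{-2\tau s^2}a_{is}\longrightarrow c_*(is)\,|1-e^{i\theta}|^{2\tau s^2}
\qquad\text{uniformly for }\theta\in[1,3].
\end{equation}
By \eqref{opuc}, the binomial series and Gauss's summation of
${}_2F_1(is,-is;1+b;1)$,
\[
Z_n:=\E e^{\pm2s\Im\varphi_{n-1}(1)}
=\prod_{k=1}^{n-1}\frac{\Gamma(1+b_k)^2}{\Gamma(1+b_k+is)\Gamma(1+b_k-is)}.
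\]
Hence $n^{-2\tau s^2}Z_n^2\to c(is)>0$. Take $I=[0,1]$, $I'=[2,3]$ and $g=2s$. By
\eqref{opuc} and rotation invariance,
\[
\E[\mathsf m_{n-1}^{-g}(I)\,\mathsf m_{n-1}^g(I')]
=Z_n^{-2}\int_I\int_{I'}a_{is}|_{\theta=t'-t}\,dt'\,dt.
\]
Let $n\to\infty$ and compare \eqref{lim} with \eqref{mixed}. Since
$g^2/\beta=2\tau s^2$, we get $c_*(is)=c(is)$. The interior of $\Omega'$ is
connected, so $c_*=c$ on $\Omega'$.

Now substitute $1/n=i(p-q)$ in $D$, and let $U_{m,j}$ be the part of degree $j$ of
the product $v_mD$. It has the stated algebraic properties by Lemma
\ref{formallem}. Insert Lemma \ref{ndep} in \eqref{exp0}, using $n\ge L/2$. The
terms with $\mu\notin\Omega'$ are $O(L^{-J/4})$, both in \eqref{exp0} and in (i).
We obtain the formula in (i) with error $O(L^{2+2\tau R^2-J/4})$, which is
$O(L^{-K})$ when $J$ is large. A term of index $j$ is $O(L^{2\tau R^2-j})$, so the
formula holds for every $J\ge K+2\tau R^2$.\qed

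\subsection{Proof of Lemma \ref{key}(ii)}
We may assume that $K$ is an integer and, by Lemma \ref{apriori}, that $L$ is
large. Since $2\tau t^2\ge|t|-\beta/16$ for real $t$, part (i) gives
\begin{equation}\label{finite}
a_\nu=O(L^{-K})\quad\text{locally uniformly for real }\nu\ge K+\beta/16.
\end{equation}
The task is to make this uniform as $\nu\to\infty$. Fix $M_0\ge2K+\beta/16$, to be
chosen later. Let $\nu_0\in[M_0,M_0+1]$ and $\nu_j=\nu_0+j$. For
$f=(f_j)_{j\ge1}\in\ell^2$, with the convention $f_0=0$, put
\[
Q(f)=\sum_{j\ge0}|\nu_{j+1}f_{j+1}-\nu_jf_j|^2,\qquad
\Xi(f)=\langle Xf,f\rangle,\qquad (Xf)_j=f_{j+1}\quad(j\ge1).
\]
Let $\J\ge0$ be the self-adjoint operator of the closed form $Q$ with domain
$\{f\in\ell^2:Q(f)<\infty\}$. Let $\mathcal R$ be multiplication by
$e^{i\theta\nu_j}$. Define the contractions
\[
\Pi_k=\mathcal R\prod_{l\ge0}(1+\epsilon_{k,l}\J)^{-1},\qquad
\epsilon_{k,l}=\frac1{(b_k+l)(b_k+l+1)}.
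\]
Since $\sum_l\epsilon_{k,l}=1/b_k$, the product converges strongly. Set
$k_*=\lceil n/\sqrt L\rceil$, so that $L_k:=2k\sin(\theta/2)\ge\sqrt L$ for
$k\ge k_*$.

\medskip\noindent\emph{Step 1: decay of the products of the $\Pi_k$.}
Hardy's inequality gives $\|f\|^2\le4Q(f)$. Also
\[
\nu_{j+1}(f_{j+1}-f_j)=(\nu_{j+1}f_{j+1}-\nu_jf_j)-f_j.
\]
Hence $\sum_j\nu_{j+1}^2|f_{j+1}-f_j|^2\le9Q(f)$, and this sum plus $\|f\|^2$ is
comparable to $Q(f)$ with absolute constants. It follows that
$Q(Xf)+Q(X^*f)\le C_0Q(f)$ with $C_0$ absolute, and that
\begin{equation}\label{obs}
\|f\|^2-\Re\Xi(f)=\frac12\sum_{j\ge0}|f_{j+1}-f_j|^2\le\frac9{2M_0^2}Q(f).
\end{equation}
If $g=(1+\epsilon\J)^{-1}f$, then
\begin{align*}
\|f\|^2-\|g\|^2&=2\epsilon Q(g)+\|f-g\|^2,\\
\Xi(f)-\Xi(g)&=\epsilon\langle\J g,X^*g\rangle+\epsilon\langle Xg,\J g\rangle+\Xi(f-g).
\end{align*}
So $|\Xi(f)-\Xi(g)|\le C_1(\|f\|^2-\|g\|^2)$ with $C_1$ absolute. On the other
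hand, $\Xi(\mathcal Rf)=e^{i\theta}\Xi(f)$.

Consider a block $k_0\le k<k_1$ with $k_0\ge k_*$ and
$t:=\sum_k1/b_k\in[M_0^{-2},2M_0^{-2}]$. By Abel summation, for large $L$,
\[
\Big|\sum_k\frac{e^{ik\theta}}{b_k}\Big|\le\frac1{b_{k_0}\sin(\theta/2)}
\le\frac{2\tau}{\sqrt L}\le\frac t2.
\]
Apply the factors of $\Pi_{k_1-1}\cdots\Pi_{k_0}$ one at a time to a unit vector
$f$, and let $\ell$ be the total loss of squared norm. The vector $g_{k,l}$
produced by the resolvent of index $(k,l)$ satisfies
\[
\|g_{k,l}\|^2\ge1-\ell,\qquad
|\Xi(g_{k,l})-e^{i(k-k_0)\theta}\Xi(f)|\le C_1\ell.
\]
Moreover $\sum_{k,l}\epsilon_{k,l}Q(g_{k,l})\le\ell/2$. Summing \eqref{obs} over
these vectors with weights $\epsilon_{k,l}$, we find
\[
t(1-\ell-C_1\ell)-\frac t2\le\frac{9\ell}{4M_0^2}\le\frac94\,t\ell.
\]
Thus $\ell$ is bounded below by a positive absolute constant.

For large $L$ we have $1/b_k\le M_0^{-2}$ when $k\ge k_*$, and
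$\sum_{k_*\le k<n}1/b_k\ge\frac\tau2\ln L-C$. So $[k_*,n)$ contains at least
$\frac14\tau M_0^2\ln L-C$ disjoint blocks. Choosing $M_0$ large in terms of $K$
and $\beta$, we obtain
\begin{equation}\label{decay}
\|\Pi_{n-1}\cdots\Pi_{k_*}\|\le CL^{-K/2}.
\end{equation}

\medskip\noindent\emph{Step 2: comparison with the Pr\"ufer phases.}
Let $f^{(k)}=(A^{(k)}_{\nu_j}/\nu_j)_{j\ge1}$, a vector of norm at most $1$. Fix
$k\ge k_*$, so that $b_k\ge10$ for large $L$. For $b\ge b_k$ put
\[
w_j(b)=\E[(S_be_{\nu_j})(\psi_{k-1})],\qquad f(b)=(w_j(b)/\nu_j)_{j\ge1}.
\]
Then $|w_j|\le1$, $f(b)\to f^{(k)}$ in $\ell^2$ as $b\to\infty$, and
$f^{(k+1)}=\mathcal Rf(b_k)$. With $\epsilon=1/(b(b+1))$, identity \eqref{i3}
reads
\[
w_j(b+1)=w_j(b)-\epsilon\nu_j^2\big(w_{j+1}(b)-2w_j(b)+w_{j-1}(b)\big).
\]
For fixed $b$, the second differences of the bounded sequence $w_j(b)$ are
therefore $O(j^{-2})$, and its first differences are $O(j^{-1})$. Hence
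$Q(f(b))<\infty$, and summation by parts against any vector of the form domain
leaves no boundary term at infinity. So $f(b)$ is in the domain of $\J$, and
\[
(1+\epsilon\J)f(b)=f(b+1)+\epsilon\nu_1w_0(b)\,(1,0,0,\dots).
\]
Lemma \ref{taylor} with $J=K$, estimate \eqref{finite} and the bound
$b\ge L_k/(2\tau)$ give $|w_0(b)|\le CL_k^{-K}$. Iterating over $b=b_k+l$, we get
\[
\|f^{(k+1)}-\Pi_kf^{(k)}\|\le Ck^{-1}L_k^{-K}.
\]
These errors sum to $O(L^{-K/2})$ over $k\ge k_*$. With \eqref{decay}, this gives
$\|f^{(n)}\|\le CL^{-K/2}$, uniformly in $\nu_0$. For real $\nu$ we also have
$|a_\nu|\le1$ and $a_{-\nu}=\overline{a_\nu}$. Therefore
\begin{equation}\label{realtail}
|a_\nu|\le\min(1,C|\nu|L^{-K/2})\le C|\nu|^{1/2}L^{-K/4},
\qquad\nu\in\R,\quad|\nu|\ge M_0+1.
\end{equation}

\medskip\noindent\emph{Step 3: complex $\nu$.}
Let $|\Re\nu|\ge M_0+1+2R$ and $0<|\Im\nu|\le R$. Consider the half disk of radius
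$2R$, centered at $\Re\nu$, that has a real diameter and contains $\nu$. Seen from
$\nu$, the diameter has harmonic measure at least
$1-\frac4\pi\arctan\frac12>\frac13$. Use \eqref{realtail} on the diameter and
Lemma \ref{apriori} on the arc. The two constants theorem gives
$|a_\nu|\le C|\nu|^{1/2}L^{B-K/12}$, where $B$ depends only on $\beta$ and $R$. As
$K$ is arbitrary, (ii) follows.\qed

\section{Proof of Theorems \ref{BE} and \ref{FH}}\label{s4}
\subsection{Proof of Theorem \ref{FH}}
Average over $\eta$ in \eqref{rep}. We find
$\E e^{2\pi i\lambda N}=\E F(\psi_{n-1})$, where $F$ interpolates $e_\lambda$
linearly between the points of $2\pi\Z$. The function $Fe_{-\lambda}$ is periodic,
and its absolutely convergent Fourier series gives
\[
\E e^{2\pi i\lambda\widetilde N}=\sum_{l\in\Z}
\frac{\sin^2\pi\lambda}{\pi^2(\lambda+l)^2}\,e^{iln\theta}a_{\lambda+l}.
\]
Fix $J\ge K+4R^2/\beta$, and then a large integer $M_2$. By Lemma \ref{key}(ii),
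the terms with $|l|>M_2$ sum to $O(L^{-K})$. In the others, insert Lemma
\ref{key}(i) and group the terms according to $\mu=\lambda+l-m$. Those with
$|\mu-\lambda|>M_2-J$ are $O(L^{-K})$ if $M_2$ is large. For each remaining $\mu$,
all pairs $|m|\le j<J$ occur, and their sum is
\[
e^{in(\mu-\lambda)\theta}\,\Psi(\mu)L^{-4\mu^2/\beta}\sum_{j<J}P_j(\mu,p,q),
\]
where
\begin{equation}\label{P}
P_j=U_{0,j}+\mu^2\sum_{0<|m|\le j}\frac{U_{m,j}}{(\mu+m)^2}.
\end{equation}
This is a polynomial, by the divisibility in Lemma \ref{key}. The terms with
$j\ge K$ or $|\Re\mu|\ge M$ are $O(L^{4(\Im\lambda)^2/\beta-K})$, and the theorem
follows.

It remains to check \eqref{Pprop}. The values of $P_0$ and $P_1(\mu,p,p)$ follow
from \eqref{first}, since $D=1$ when $p=q$. At $\lambda=0$ the theorem gives
$\sum_{1\le j<K}P_j(0,p,q)=O(L^{-K})$, because $\Psi(m)=\delta_{m0}$. Fix $\theta$
and let $n\to\infty$. By homogeneity,
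$P_j(0,e^{-i\theta/2},e^{i\theta/2})=0$ for all $\theta$, so $P_j(0,p,q)=0$.\qed

\subsection{Proof of Theorem \ref{BE}}
Let $r_K(\lambda)$ be the remainder in Theorem \ref{FH}. It is entire and vanishes
at $0$. If $K'\ge K+1/\beta$, then $r_{K'}=O(L^{-K})$ on $|\lambda|\le1/2$, and
the Schwarz lemma gives $|r_{K'}(\lambda)|\le C|\lambda|L^{-K}$ there. For real
$\lambda$, each term of $r_K-r_{K'}$ obeys the same bound, since $P_j(0,p,q)=0$
for $j\ge1$ and $\Psi(m)=0$ for $m\ne0$. Thus
$|r_K(\lambda)|\le C|\lambda|L^{-K}$ on $[-\frac12,\frac12]$.

For $j\in\Z$, the integral of $\sin((2j+1)\pi\lambda)/\sin\pi\lambda$ over this
interval is the sign of $2j+1$. With $z=k+\frac12-n\theta/(2\pi)$, we obtain
\[
\P[N\le k]=\frac12-\frac12\int_{-1/2}^{1/2}
\frac{\Im[e^{-2\pi i\lambda z}\,\E e^{2\pi i\lambda\widetilde N}]}{\sin\pi\lambda}\,d\lambda.
\]
Insert Theorem \ref{FH}. The remainder contributes $O(L^{-K})$. We have
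$e^{imn\theta}=(-1)^me^{-2\pi imz}$ and
$\sin\pi(\lambda+m)=(-1)^m\sin\pi\lambda$. So the substitution $t=\lambda+m$ joins
the remaining integrals into $F_K(z)$.\qed

\subsection{Proof of Corollaries \ref{sharp} and \ref{local}}
We have $L^{-4t^2/\beta}=e^{-2\pi^2\sigma^2t^2}$ and
\[
\mathcal G(z/\sigma)=\frac12+\int_0^\infty e^{-2\pi^2\sigma^2t^2}\,
\frac{\sin2\pi tz}{\pi t}\,dt.
\]
Also $|\Psi(t)/\sin\pi t-1/(\pi t)|\le Ct$ on $(0,M]$. Hence
$F_1(z)=\mathcal G(z/\sigma)+O(\sigma^{-2})$ uniformly in $z$.

Put $y=k-n\theta/(2\pi)$. On $[y/\sigma,(y+1)/\sigma)$, the distribution function
of $\widetilde N/\sigma$ is constant and equals
$\mathcal G((y+\frac12)/\sigma)+O(\sigma^{-2})$. Its largest distance from
$\mathcal G$ on this interval is
$\mathcal G'(y/\sigma)/(2\sigma)+O(\sigma^{-2})$. The supremum over $k$ is
$(2\sqrt{2\pi}\,\sigma)^{-1}+O(\sigma^{-2})$, which proves Corollary \ref{sharp}.

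For Corollary \ref{local}, note that $s$ is bounded and that
\[
\P[N=k]=\int_{-1/2}^{1/2}e^{-2\pi i(t+is)y}\,\E e^{2\pi i(t+is)\widetilde N}\,dt.
\]
Insert Theorem \ref{FH} and use $e^{imn\theta}=e^{-2\pi imy}$. The choice of $s$
gives
\[
e^{-2\pi i(t+is)y}L^{-4(t+is)^2/\beta}=e^{-y^2/(2\sigma^2)}e^{-2\pi^2\sigma^2t^2},
\]
and \eqref{llt} follows. For \eqref{llt2}, take $K=1$ and expand $\Psi(t+is)$ to
second order in $t$. The linear term integrates to zero, and $\Psi(is)\ge1$ by
\eqref{c}.

Finally, apply Theorem \ref{FH} with a larger $K$ and differentiate twice at
$\lambda=0$ by Cauchy's formula. Using $\Psi_K(0)=1$ and
$\Psi(m+\lambda)=c(m)\lambda^2/m^2+O(\lambda^3)$ for $m\ne0$, we obtain
\eqref{var}.\qed

\section{Results for the Sine$_\beta$ process}\label{s5}
\begin{proof}[Proof of Corollary \ref{sine}]
Fix $x>2$ and take $\theta=x/n$. By \cite{KS}, $N_n(0,x/n)$ converges in law to
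the number of points of Sine$_\beta$ in $[0,x]$. By \eqref{rep} and Lemma
\ref{apriori}, its exponential moments of every order are bounded in $n$. So the
probabilities, moments and generating functions all converge. Also $L\to x$ and
$p,q\to1/x$. Since the constants in Theorem \ref{FH} do not depend on $n$ or
$\theta$, that theorem passes to the limit. The deductions of the other three
statements in \S\ref{s4} then apply unchanged.
\end{proof}

\section{Application: the pair correlation function}\label{s6}
We shall differentiate \eqref{var} twice, which requires some regularity of
$\rho$. Qu and Valk\'o \cite[Theorems 1 and 2]{QV} prove that, for $x>0$,
\[
\rho(x)=\frac1{4\pi^2}+\frac1{2\pi^2}\sum_{k\ge1}\omega_k\Re h_k(x),\qquad
|\omega_k|\le Ck^{-1-\beta},
\]
where $h_0=1$, $|h_k|\le1$ and
\[
\frac\beta4xh_k'=\frac k2\Big(k+\frac\beta2\Big)h_{k-1}-k^2h_k
+\frac k2\Big(k-\frac\beta2\Big)h_{k+1}+\frac{i\beta}4kxh_k.
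\]

\begin{lem}\label{holder}
Let $\alpha=\min(1,\beta/4)$. Then $|\rho(x)-\rho(x')|\le C|x-x'|^\alpha$ for
$x,x'\ge1$.
\end{lem}
\begin{proof}
The equation gives $|h_k'|\le Ck^2$ on $[1,\infty)$. Hence
$|h_k(x)-h_k(x')|\le C(k^2|x-x'|)^\alpha$, and $\sum_kk^{2\alpha-1-\beta}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
The variance of the number of points in $[0,x]$ is
\[
\Sigma(x)=\frac x{2\pi}+2\int_0^x(x-t)\Big(\rho(t)-\frac1{4\pi^2}\Big)dt.
\]
So $4\pi^2\rho=1+2\pi^2\Sigma''$. Let $K'\ge K+2K/\alpha$ be an integer. Let
$\Sigma_{K'}$ be the explicit part of \eqref{var} at order $K'$, with $L=n\theta=x$
and $p=q=1/x$. By Corollary \ref{sine}, $E=\Sigma-\Sigma_{K'}$ is $O(x^{-K'})$.
The third derivative of $\Sigma_{K'}$ is bounded on $[2,\infty)$, so Lemma
\ref{holder} gives $|E''(x+t)-E''(x)|\le C|t|^\alpha$ for large $x$ and $|t|\le1$.
Comparing $E''$ with a second difference of step $t\in(0,1]$, we get
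\[
|E''(x)|\le C(t^{-2}x^{-K'}+t^\alpha).
\]
The choice $t=x^{-K/\alpha}$ yields $E''(x)=O(x^{-K})$.

It remains to differentiate $\Sigma_{K'}$. Its logarithmic term contributes
$-4/(\beta x^2)$ to $2\pi^2\Sigma_{K'}''$. By \eqref{Pprop}, $\Psi_{K'}''(0)$ has
no term of order $1/x$, so the other nonoscillating terms begin at $x^{-4}$. The
term of index $m\ne0$ contributes $c(m)e^{imx}x^{-4m^2/\beta}$ times a polynomial
in $1/x$ with constant term $1$. Discarding the terms that are $O(x^{-K})$ gives
the expansion. Finally, for an integer $m\ge1$,
\[
\prod_{k=1}^{n-1}\frac{\Gamma(1+b_k)^2}{\Gamma(1+b_k+m)\Gamma(1+b_k-m)}
=\prod_{l=1}^m\prod_{k=1}^{n-1}\frac{k-\tau(l-1)}{k+\tau l}.
\]
After multiplication by $n^{\tau m^2}$, this tends to
$\prod_{l=1}^m\Gamma(1+\tau l)/\Gamma(1-\tau(l-1))$. By \eqref{c}, this is the
stated formula for $c(m)$.
\end{proof}

For $\beta=2$ only $c(\pm1)=1$ survives. For $\beta=4$ only $c(\pm1)=\pi/4$ and
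$c(\pm2)=1/4$ survive. Both agree with the classical pair correlation functions.

\begin{thebibliography}{99}
\bibitem{As} T. Assiotis, BKT transition for Sine$_\beta$, arXiv:2610.13484.
\bibitem{BT} E. Basor and C. Tracy, The Fisher-Hartwig conjecture and
generalizations, Physica A 177 (1991).
\bibitem{Be} F. Berezin, Quantization in complex symmetric spaces, Math. USSR
Izv. 9 (1975).
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali,
Fisher-Hartwig asymptotics and critical moments for the circular beta ensemble,
arXiv:2611.02205.
\bibitem{CN} R. Chhaibi and J. Najnudel, On the circle,
$GMC^\gamma=\varprojlim C\beta E_n$ for $\gamma=\sqrt{2/\beta}$ $(\gamma\le1)$,
arXiv:1904.00578.
\bibitem{CK} T. Claeys and I. Krasovsky, Toeplitz determinants with merging
singularities, Duke Math. J. 164 (2015).
\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s, Diffusion
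and mixing in fluid flow, Ann. of Math. 168 (2008).
\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel,
and Toeplitz+Hankel determinants with Fisher-Hartwig singularities, Ann. of Math.
174 (2011).
\bibitem{DM} L. Dumaz and M. Malvy, Long-range correlation of the Sine$_\beta$
point process, arXiv:2603.15289.
\bibitem{FTW} R. Feng, G. Tian and D. Wei, The Berry-Esseen theorem for circular
$\beta$-ensemble, arXiv:1905.09448.
\bibitem{For} P. Forrester, \emph{Log-Gases and Random Matrices}, Princeton
University Press, 2010.
\bibitem{FF} P. Forrester and N. Frankel, Applications and generalizations of
Fisher-Hartwig asymptotics, J. Math. Phys. 45 (2004).
\bibitem{Ha} F. D. M. Haldane, Effective harmonic-fluid approach to low-energy
properties of one-dimensional quantum fluids, Phys. Rev. Lett. 47 (1981).
\bibitem{Ki} R. Killip, Gaussian fluctuations for $\beta$ ensembles, Int. Math.
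Res. Not. (2008).
\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices:
from Poisson to clock via random matrix ensembles, Duke Math. J. 146 (2009).
\bibitem{LN} G. Lambert and J. Najnudel, Subcritical multiplicative chaos and the
characteristic polynomial of the C$\beta$E, arXiv:2407.19817.
\bibitem{NV} J. Najnudel and B. Vir\'ag, Uniform point variance bounds in
classical beta ensembles, arXiv:1904.00858.
\bibitem{QV} Y. Qu and B. Valk\'o, On the pair correlation function of the
Sine$_\beta$ process, arXiv:2509.15446.
\bibitem{SLMS} N. Smith, P. Le Doussal, S. Majumdar and G. Schehr, Full counting
statistics for interacting trapped fermions, arXiv:2106.05014.
\end{thebibliography}
\end{document}
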